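\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\setlist[itemize]{leftmargin=*}
\setlist[enumerate]{leftmargin=*,label=(\roman*),ref=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
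\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\title{Crossings and conduction in dependent random media\\ without the FKG inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random graphs in $\R^d$, $d\ge2$, obtained by applying an arbitrary finite-range rule to a stationary random field which is i.i.d.\ or, more generally, strongly mixing at a polynomial rate. We prove that, if such a graph has an infinite cluster, then after an arbitrarily sparse independent sprinkling it percolates in slabs, it has order $\ell^{d-1}$ disjoint crossings of a box of side $\ell$ except with probability $e^{-c\ell^{d-1}}$, and its effective homogenized matrix is positive definite. This is a Grimmett--Marstrand theorem with no assumption of positive association, lattice symmetry or finite energy. The square-root trick is replaced by a consequence of Bourgain's sharp threshold theorem. As an application we obtain the same conclusions, without sprinkling, for the hard-sphere gas in its strong mixing regime, at every connection radius above the percolation threshold.
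\end{abstract}

\noindent\textbf{MSC2020:} 60K35; 60K37; 60G55; 82B21; 82B43\\
\textbf{Keywords:} Dependent percolation; Grimmett--Marstrand theorem; effective homogenized matrix; sharp thresholds; hard spheres

\section{Introduction}
\subsection{Crossings and transport in correlated media}
A disordered conductor is commonly described by a stationary random graph in $\R^d$ whose edges are resistors, or possible jumps of a particle. Homogenization theory reduces its large-scale behaviour to an effective matrix $D$, and does so under little more than ergodicity \cite{ZP,Fa}. It does not tell whether $D$ is degenerate. An infinite cluster is necessary for conduction. To show that it is sufficient one looks for order $\ell^{d-1}$ disjoint crossings of a box of side $\ell$ \cite{CC}. For Bernoulli percolation these exist in the whole supercritical phase, by the slab theorem of Grimmett and Marstrand \cite{GM}. In the continuum, Tanemura \cite{Ta} treated the Poisson--Boolean model with fixed radius, and Faggionato and Hartarsky \cite{FH} treated symmetric finite-range random connection models on marked Poisson processes (see also \cite{Pe}).

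The atoms of an amorphous solid and the grains of a composite do not form a Poisson process, since they exclude one another. For such media the FKG inequality fails. That inequality enters \cite{GM,FH} through the square-root trick: if a union of two increasing events is very likely, then so is one of them. The later proofs which dispense with lattice symmetries \cite{MT,CMT,DERST} rely on it as well. Accordingly, the theory has been extended to positively associated models, such as FK-Ising percolation \cite{Bod}, positively correlated Gaussian fields \cite{DGRS,Se} and Voronoi percolation \cite{DS}, and to models closely tied to these, such as double random currents \cite{GPPS}.

Much less is known otherwise. Decision-tree methods handle the subcritical phase of models with short-range dependence (see e.g.\ \cite{HeMo}). For symmetric planar Gaussian fields, the phase transition was analysed without FKG in \cite{MRV}. For hard spheres and other Gibbs processes there are criteria for the existence of an infinite cluster \cite{Ar,St}, but we know of no result on its geometry down to the threshold. Finally, sprinkling is known to regularize any subgraph of $\Z^d$ in which \emph{every} vertex belongs to an infinite cluster \cite{BHS,BT}. That hypothesis rules out the main obstacle, namely large walls avoided by the infinite cluster. Stationarity alone does not rule them out: H\"aggstr\"om and Mester \cite{HaMe} built a stationary planar percolation whose infinite open cluster coexists with an infinite closed one even after sprinkling.

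\subsection{Main results}
We show that mixing is enough. By a \emph{medium} we mean a graph produced by any finite-range rule from a strongly mixing field (Definition~\ref{def:medium}). The rule need not be monotone or symmetric, and the graph need not have finite energy or a unique infinite cluster. Theorem~\ref{th:main} states that, if a medium percolates, then an arbitrarily sparse sprinkling gives it the three properties established in \cite{FH} for Poisson models: the crossing estimate with surface-order tails, percolation in slabs, and non-degeneracy of $D$. When the underlying field is i.i.d.\ we also bound the size of finite clusters (Theorem~\ref{th:finite}).

In many families of models a small increase of the parameter contains a sprinkling, and then the result holds in the whole supercritical phase. Section~\ref{sec:appl} shows this for percolation in a correlated environment and for Cox--Boolean models. Our principal example is the hard-sphere gas, with centres joined when they are within distance $r$. Increasing $r$ is not a sprinkling. Nevertheless we prove the three properties for every $r>r_c$, for all activities below an explicit bound which guarantees strong mixing (Theorem~\ref{th:hs}).

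We do not treat edges of unbounded length, nor the critical point itself. Our theorem contains the Poisson--Boolean model with bounded radii. It does not contain every marked model of \cite{FH}, because for a general connection function new points need not be able to join all old ones.

\subsection{Proof outline and origin of the ideas}
The central step is a substitute for the square-root trick (Proposition~\ref{prop:sqrt}), proved for media driven by i.i.d.\ variables. We deduce from Bourgain's theorem \cite{Bou} that a connection event becomes very likely after sprinkling, unless it can be made unlikely by deleting a \emph{bounded deterministic} set of cells. If two events both stay away from probability one, we can therefore spoil both at once. On the other hand, no bounded set spoils the connection of a large box to infinity. This rests on the infinite cluster having one end, which needs a separate argument since edges cannot be closed at will. Sharp thresholds were used in related contexts in \cite{CMT,MRV}; to our knowledge this way of using them is new.

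In Section~\ref{sec:explore} we insert this substitute into the exploration of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. The scheme of that section, with its seeds and mid-points, is theirs, and its concluding comparison goes back to Hutchcroft \cite{Hu}. Dependence forces us to keep successive explorations at a distance from each other, and we bridge the gaps with a further layer of sprinkling. Large clusters are then merged as in Benjamini and Tassion \cite{BT}.

In Section~\ref{sec:proof} we approximate a mixing field by a finite-range function of i.i.d.\ variables, sampling blocks colour by colour in the spirit of \cite{BrKa}. The error is absorbed in the sprinkling by an interpolation in the style of \cite{AG,DGRS}. A Poincar\'e inequality makes the cost of this polynomial in the block size, which is why polynomial mixing suffices. Section~\ref{sec:hs} removes the sprinkling for hard spheres. It uses the enhancement method of \cite{AG} (see \cite{FPR} for Poisson points), with a local construction which respects the hard core.

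\section{Model and main results}\label{sec:model}
\subsection{Media and sprinkling}
Fix $d\ge2$. We call $Q_v:=v+[-\frac12,\frac12)^d$ a \emph{cell} and identify it with $v\in\Z^d$. Two cells are \emph{adjacent} if $|v-w|_\infty=1$, and a \emph{chain} is a sequence of successively adjacent cells. For $F\subset\Z^d$, let $B_n(F)$ be the set of cells at $\ell^\infty$-distance at most $n$ from $F$. We set $B_n(v):=B_n(\{v\})$ and $B_n:=B_n(0)$.

The vertices of our graphs are located in $\R^d$, finitely many in each cell; distinct vertices may share a location. For a set of cells $W$, we write $H|W$ for the subgraph of $H$ induced by the vertices in these cells, and $H\setminus W:=H|W^c$. For sets of cells $S,T$, the notation ``$S\lr T$ in $W$'' means that a path of $H|W$ joins a vertex in $S$ to a vertex in $T$.

We write $\cL(\cdot\,|\,\cdot)$ for conditional laws. Two measures are \emph{$\delta$-close} if $e^{-\delta}\mu\le\nu\le e^{\delta}\mu$; for $\delta=\infty$ this imposes nothing.

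\begin{Assumption}[Strong mixing]\label{ass}
The field $X=(X_v)_{v\in\Z^d}$ is stationary, with values in a standard Borel space. There is a non-increasing $\psi:\N\to[0,\infty]$ with $\psi(n)=o(n^{-7d})$ such that, for all $n$ and all finite $W\subset\Z^d\setminus\{0\}$, the laws $\cL(X_0|X_W)$ and $\cL(X_0|X_{W\cap B_n})$ are a.s.\ $\psi(n)$-close.
\end{Assumption}

This is a polynomial version of the strong spatial mixing of high-temperature Gibbs fields. It holds with $\psi=0$ for i.i.d.\ fields, such as the restrictions of a marked Poisson process to the cells.

\begin{Definition}[Medium]\label{def:medium}
A \emph{medium} is a graph $G=G(X)$, depending measurably on a field $X$ which satisfies Assumption~\ref{ass}, such that
\begin{enumerate}
\item the map $X\mapsto G(X)$ commutes with the translations of $\Z^d$;
\item edges join vertices in equal or adjacent cells, and $G|W$ is a function of $X_{B_1(W)}$ for every $W$;
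\item the numbers of vertices and edges of $G|B_1$ have finite mean.
\end{enumerate}
The medium is \emph{elementary} if $X$ is i.i.d. It \emph{percolates} if it has an infinite cluster a.s.
\end{Definition}

Range one in (ii) is a normalization. A rule of any finite range gives a medium once the cells are grouped into large cubes and the unit of length is changed.

\begin{Definition}[Sprinkling]\label{def:sprinkling}
Let $t\in(0,1)$. Declare each cell a \emph{hub} with probability $t$, independently of the other cells and of $X$. The graph $G_t$ is obtained from $G$ by adding, for each hub $v$, a vertex at $v$ joined to all other vertices in $B_1(v)$, hubs included.
\end{Definition}

The precise form of the sprinkling is immaterial, in the following sense. A random graph $H'$ \emph{emulates} $H$ if there are a constant $R$, a coupling of the two graphs, and a random map $\iota$ from the vertices of $H$ to those of $H'$ with two properties: $|\iota(x)-x|\le R$ for all $x$, and for each edge $\{x,y\}$ of $H$ a path of $H'$ joins $\iota(x)$ to $\iota(y)$ within distance $R$ of $x$.

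\subsection{Crossings and transport}
As in \cite{FH}, a \emph{left-right (LR) crossing} of $\Lambda_\ell:=[-\ell,\ell]^d$ is a self-avoiding path in $\R\times[-\ell,\ell]^{d-1}$ which starts in $\{x_1<-\ell\}$, ends in $\{x_1>\ell\}$, and has its other vertices in $\Lambda_\ell$. Crossings in the other directions are defined likewise. Given a medium, let $\cI$ be the union of its infinite clusters. The \emph{effective homogenized matrix} is the symmetric matrix $D$ such that
\begin{equation}\label{eq:D}
a\cdot Da=\inf_f\ \frac12\,\bbE\Big[\sum_{x\in\cI\cap Q_0}\ \sum_{y\sim x}\big(a\cdot(y-x)+f(y)-f(x)\big)^2\Big],\qquad a\in\R^d.
\end{equation}
The infimum is over bounded measurable functions $f(x)=f(x,X)$ which are invariant under simultaneous $\Z^d$-translations of $x$ and $X$. Up to normalization, this is the $\Z^d$-stationary form of the matrix in \cite[Appendix A]{FH}.

\begin{Definition}[Conductor]\label{def:conductor}
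A medium is a \emph{conductor} if, for some $c>0$ and $L<\infty$:
\begin{enumerate}
\item in each coordinate direction and for all large $\ell$, the maximal number $\cN_\ell$ of vertex-disjoint crossings of $\Lambda_\ell$ contained in $\cI$ satisfies
\[\bbP\big(\cN_\ell\ge c\,\ell^{d-1}\big)\ge1-\exp\big(-c\,\ell^{d-1}\big);\]
\item the slab $\R^2\times[-L,L]^{d-2}$ a.s.\ contains an unbounded path;
\item $a\cdot Da\ge c|a|^2$ for all $a\in\R^d$.
\end{enumerate}
\end{Definition}

Our main result is the following.

\begin{Theorem}[Percolation implies conduction]\label{th:main}
Let $G$ be a percolating medium and $t\in(0,1)$. Then $G_t$ has a.s.\ a unique infinite cluster and is a conductor. Every medium which emulates $G_t$ is a conductor.
\end{Theorem}

The sprinkling cannot be omitted, as the subgraph of $\Z^d$ made of all edges parallel to $e_1$ shows. The proof is completed in Section~\ref{sec:proof}. Along the way, in Section~\ref{sec:explore}, we obtain the next estimate.

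\begin{Theorem}[Finite clusters]\label{th:finite}
Let $G$ be a percolating elementary medium and $t\in(0,1)$. Let $\cS$ consist of $Q_0$ and of the cells visited by the clusters of $G_t$ which meet $Q_0$. There are $c,C>0$ such that, for all $n\ge1$,
\[\bbP(n\le\diam\cS<\infty)\le Ce^{-cn},\qquad \bbP(n\le|\cS|<\infty)\le Ce^{-cn^{(d-1)/d}}.\]
\end{Theorem}

\section{Application to dependent percolation and to hard spheres}\label{sec:appl}
In this section a random object is called \emph{local} if it is obtained from a field satisfying Assumption~\ref{ass} by a finite-range rule commuting with $\Z^d$-translations.

\subsection{Lattice models}
\begin{Corollary}\label{cor:lattice}
Let $\omega$ be a local bond percolation on $\Z^d$ with an infinite cluster. For every $\e>0$, the union of $\omega$ with an independent Bernoulli percolation of parameter $\e$ is a conductor.
\end{Corollary}
\begin{proof}
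Take cells so large that $\omega$ is a medium. The Bernoulli percolation contains a union of independent percolations of parameter $3^{-d}\e$, one on the edges inside $B_1(v)$ for each $v$. Declare $v$ a hub if its percolation is entirely open, and map the hub to a lattice site in its cell. This is an emulation, so Theorem~\ref{th:main} applies.
\end{proof}

For example, let $(J_e)$ be a local field with values in $[1,\infty]$, and open each edge $e$ with conditional probability $1-e^{-\beta J_e}$. Any increase of $\beta$ adds at least an independent Bernoulli percolation. Hence the model is a conductor for all $\beta>\beta_c$.

\subsection{Boolean models}
Consider a local process of balls with bounded radii, such that the number of centres in a cell has a finite second moment. Its \emph{Boolean graph} joins the centres of intersecting balls. The centres may form, for instance, a Mat\'ern hard-core process of type I or II, a Mat\'ern cluster process, or a lattice with bounded i.i.d.\ perturbations.

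\begin{Corollary}\label{cor:boolean}
Suppose that the Boolean graph percolates. Then it becomes a conductor when we add balls of any radius $\varrho>0$ centred at an independent Poisson process of any intensity $\e>0$.
\end{Corollary}
\begin{proof}
Take large cells, and split the Poisson process into independent processes of intensity $3^{-d}\e$, one in $B_1(v)$ for each $v$. Declare $v$ a hub if its balls cover the cells of $B_1(v)$, and map the hub to the centre of one of them. This is again an emulation.
\end{proof}

In particular, consider a Cox process with intensity $\lambda\theta(x)\,dx$, where $\theta$ is a local field lying between two positive constants, and give it bounded i.i.d.\ radii. Its Boolean graph is a conductor for all $\lambda>\lambda_c$.

\subsection{Hard spheres}
The hard-sphere gas with diameter $1$ and activity $\lambda>0$ is the point process $\xi$ with the following conditional laws. Given $\xi$ outside a bounded set, its restriction to the set is a Poisson process of intensity $\lambda$, conditioned on all distances in $\xi$ being at least $1$. Let $v_d$ be the volume of the unit ball. For $\lambda<e/v_d$ this process is unique in law, hence stationary, and it has strong spatial mixing \cite{MP}. Let $G^r$ be the graph joining the points of $\xi$ at distance at most $r$, and set
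\[r_c(\lambda):=\inf\{r:G^r\text{ percolates}\}\ge1.\]

\begin{Theorem}[Hard spheres]\label{th:hs}
For $d\ge2$, $0<\lambda<e/v_d$ and every $r>r_c(\lambda)$, the graph $G^r$ is a conductor.
\end{Theorem}

The proof is in Section~\ref{sec:hs}. The bound on $\lambda$ is used only through strong spatial mixing.

\begin{Remark}
Give each pair of spheres the tunnelling conductance $e^{-\beta|x-y|}$, and insert these weights in \eqref{eq:D}. By monotonicity the resulting matrix is at least $c(r)e^{-\beta r}\,\mathbb I$, for all $\beta>0$ and $r>r_c$. This is the lower bound predicted by the critical path analysis of \cite{AHL}.
\end{Remark}

\section{Preliminaries}\label{sec:prelim}
Positive constants $c,C$ may change from line to line. A \emph{Bernoulli$(t)$ set} contains each cell independently with probability $t$.

\subsection{Mixing}
Let $\Lambda,W$ be finite and disjoint, and let $W\cap B_n(\Lambda)\subset W'\subset W$. Revealing the cells of $\Lambda$ one at a time, we get from Assumption~\ref{ass} that a.s.
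\begin{equation}\label{eq:mix}
\cL(X_\Lambda|X_W)\ \text{ and }\ \cL(X_\Lambda|X_{W'})\ \text{ are }\ 2|\Lambda|\psi(n)\text{-close}.
\end{equation}
In particular $X$ is ergodic, and Assumption~\ref{ass} is preserved when cells are grouped. It is also preserved when an independent i.i.d.\ field is adjoined to $X$. Thus $G_t$ is a medium whenever $G$ is.

\subsection{Hubs}
A \emph{connection event} is an event $A=\{S\lr T\text{ in }W\}$ for the sprinkled graph, with $W$ finite. We let $A^{+F}$ be the event that $A$ holds once all cells of $F$ are made hubs. A cell is \emph{pivotal} if the occurrence of $A$ depends on whether it is a hub.

\begin{Lemma}[Hubs dominate local changes]\label{lem:hubs}
Let $A$ be a connection event.
\begin{enumerate}
\item Suppose that two realizations of the field and of the hubs agree outside $J\subset\Z^d$. If the first is in $A$, then the second is in $A^{+B_1(J)}$.
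\item Let the field have any law. Suppose that cells are hubs independently of each other and of the field, with probabilities at least $t$. Then, for finite $F$,
\[\bbP(A^{+F}\setminus A)\le t^{-|F|}\sum_{v\in F}\bbP(v\text{ is pivotal}).\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) The two graphs agree outside $B_1(J)$. In a path realizing $A$, replace each vertex in $B_1(J)$ by the hub of its cell. After removing repetitions, this is a path through the same cells.

(ii) Make the cells of $F$ hubs one after the other. On $A^{+F}\setminus A$, some $v\in F$ is pivotal once its predecessors have been made hubs. For a given $v$, the probability of this is the conditional probability that $v$ is pivotal given that its predecessors are hubs. It is at most $t^{-|F|}\bbP(v\text{ is pivotal})$.
\end{proof}

Suppose that $G$ is elementary. Let $Y_v$ consist of $X_v$ and the hub variable of $v$, and let $\bbP_u$ be the law of the i.i.d.\ field $Y$ when hubs have density $u$. The \emph{total influence} of $A$ is
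\[I_u(A):=\sum_v\bbE_u\big[\Var(\mathbf 1_A\,|\,Y_w,\,w\ne v)\big].\]
The term of index $v$ is the probability that $A$ fails, but holds after resampling $Y_v$. By Lemma~\ref{lem:hubs}(i) it is at most $\bbP_u(A^{+B_1(v)}\setminus A)$. The Efron--Stein inequality, Lemma~\ref{lem:hubs}(ii) and Russo's formula now give
\begin{equation}\label{eq:russo}
\bbP_u(A)\big(1-\bbP_u(A)\big)\le I_u(A)\le C(d,t)\,\frac{d}{du}\bbP_u(A),\qquad u\in[t,1).
\end{equation}

\begin{Lemma}[Boxes of hubs]\label{lem:split}
For $t\in(0,1)$ and $j\ge1$ there is $\eta\in(0,1)$ such that a Bernoulli$(t)$ set can be realized as $\Gamma\cup B_j(\chi)$, where $\chi$ is a Bernoulli$(\eta)$ set independent of the random set $\Gamma$.
\end{Lemma}
\begin{proof}
Let $(1-s)^{|B_j|}=1-t$. A Bernoulli$(t)$ set is the union over $w$ of independent Bernoulli$(s)$ subsets of $B_j(w)$. To sample one of these, first sample it conditioned to be a proper subset, and then, with probability $\eta:=s^{|B_j|}$, replace it by $B_j(w)$. Let $\Gamma$ be the union of the conditioned samples.
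\end{proof}

\subsection{Uniqueness}
The next lemma is the argument of Burton and Keane \cite{BuKe}.

\begin{Lemma}\label{lem:BK}
Let $G$ be a medium and $t\in(0,1)$. Almost surely, $G_t\setminus F$ has at most two infinite clusters for every finite $F$, and $G_t$ has at most one.
\end{Lemma}
\begin{proof}
If the first claim fails, then for some $n$, with positive probability, three infinite clusters of $G_t\setminus B_n$ meet $B_{n+1}$. This event is independent of the hubs in $B_n$. So with positive probability it holds and all cells of $B_n$ are hubs. In that case, contracting the connected graph $G_t|B_n$ produces a cut vertex with three infinite branches. Among disjoint translates of $B_n$ in $B_m$, the mean number of such boxes is at least $cm^d$. By the counting lemma of \cite{BuKe}, their number is at most the number of vertices in $B_{m+1}\setminus B_m$, whose mean is $O(m^{d-1})$. This is a contradiction.

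By ergodicity, the number of infinite clusters of $G_t$ is a constant, at most two. It is not two, since filling a large box with hubs would merge the clusters with positive probability.
\end{proof}

\subsection{From connections to crossings}
\begin{Proposition}[Renormalization]\label{prop:renorm}
Let $H$ be a medium with a.s.\ at most one infinite cluster, and suppose that
\begin{equation}\label{eq:FS}
\lim_{\rho\to\infty}\ \liminf_{N\to\infty}\ \bbP\big(B_\rho\lr B_\rho(Ne_i)\text{ in }B_{5N}\big)=1,\qquad i=1,\dots,d.
\end{equation}
Then every medium $H'$ which emulates $H$ is a conductor.
\end{Proposition}
\begin{proof}
Call $z\in\Z^d$ \emph{good} if both of the following hold in $H$:
\begin{itemize}
\item $B_\rho(Nz)\lr B_\rho(Nz+Ne_i)$ in $B_{5N}(Nz)$ for all $i$;
\item the vertices in $B_\rho(Nz)$ which are connected to $B_{N/2}(Nz)^c$ are all connected to one another in $B_N(Nz)$.
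\end{itemize}
For fixed $\rho$, the probability of the second event tends to $1$ as $N\to\infty$, by uniqueness. Goodness of $z$ depends only on the field in $B_{5N+1}(Nz)$. By \eqref{eq:mix}, for large $N$, conditioning on the states of sites at distance at least $12$ from $z$ at most doubles the probability that $z$ is not good. By \cite[Theorem 1.3]{LSS}, for any $p<1$ we can thus fix $\rho$, and then $N$ large, so that the good sites contain a Bernoulli$(p)$ set.

For good $z$ pick a vertex $x_z$ as in the second event. If $z,z'$ are good nearest neighbours, then $x_z$ is connected to $x_{z'}$ in $H|B_{6N}(Nz)$. Hence $\iota(x_z)$ is connected to $\iota(x_{z'})$ in $H'|B_{7N}(Nz)$.

Call a site $z$ of the lattice $\mathbb L:=40\Z\times(20\Z)^{d-1}$ \emph{open} if all sites of $z+[-20,20)\times[-10,10)^{d-1}$ lie in the Bernoulli$(p)$ set. This is an independent site percolation on $\mathbb L$, which we take to be supercritical in planes. An open path of $\mathbb L$ yields a path of $H'$ within $7N$ cells of its dilation by $N$, and disjoint open paths yield disjoint paths. This proves (ii) in Definition~\ref{def:conductor}.

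For (i) we use the following fact on supercritical site percolation on $\Z^2$, which is \cite[Lemma 6.4]{FH} with $L\to\infty$. With probability at least $1-e^{-cM}$, there are $cM$ disjoint infinite open paths which start on the left side of an $M\times M$ square and first leave it through the right side. Let $M:=\lfloor\ell/(12N)\rfloor$, and take a box of $M^d$ sites of $\mathbb L$, centred as nearly as possible at $0$. Its dilation by $N$ has half-width $5\ell/3+O(N)$ in the first direction and $5\ell/6+O(N)$ in the others. Its $M^{d-2}$ planes parallel to $e_1,e_2$ are independent. The above event thus holds in at least half of them, except with probability
\[2^{M^{d-2}}\exp(-cM^{d-1}/2).\]
Each of the resulting unbounded paths of $H'$ contains a LR crossing of $\Lambda_\ell$. Other directions are treated in the same way.

For (iii) we may suppose that $|a_1|=|a|_\infty=1$. The displacement along each of these crossings is at least $2\ell$ in the first coordinate, at most $5\ell/3+O(N)$ in the second, and $O(N)$ in the others. Let $f$ be bounded and $\ell$ a large integer. Then the increments of $x\mapsto a\cdot x+f(x)$ along each crossing sum to at least $\ell/4$ in absolute value. Let $V$ be the number of vertices of $H'$ in $B_{\ell+2}$. By the Cauchy--Schwarz inequality, the sum of the squared increments along $c\ell^{d-1}$ disjoint crossings is at least $(c\ell^d/4)^2/V$. With probability at least $1/3$, the crossings exist and $V\le2\bbE V\le C\ell^d$. Taking expectations and using stationarity, the functional in \eqref{eq:D} is bounded below by a positive constant independent of $f$ and $a$.
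\end{proof}

\section{Connections without the FKG inequality}\label{sec:conn}
In this section and the next, $G$ is a percolating elementary medium. We first show that its sprinkled infinite cluster cannot be cut in two.

\begin{Lemma}[One end]\label{lem:oneend}
Let $t\in(0,1)$. Almost surely, $G_t\setminus F$ has exactly one infinite cluster for every finite $F$.
\end{Lemma}
\begin{proof}
The idea is that, in a cluster with two ends, exactly one of three distant boxes lies between the other two. By \eqref{eq:russo} it must be nearly deterministic which one, and this is impossible because the boxes can be permuted by small moves.

Suppose that the claim fails. By ergodicity and Lemma~\ref{lem:BK}, the probability that $G_t\setminus B_\rho$ has two infinite clusters then tends to $1$ as $\rho\to\infty$. Couple $G_{t/2}\subset G_t$, and let $\cI$ be the infinite cluster of $G_t$. Call a cell $x$ \emph{regular} if
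\begin{enumerate}[label=(\alph*)]
\item $B_\rho(x)$ meets the infinite cluster of $G_{t/2}$, and $G_t\setminus B_\rho(x)$ has two infinite clusters;
\item the vertices of $\cI$ in $B_{\rho+1}(x)$ are connected to one another in $G_t|B_M(x)$;
\item every finite cluster of $G_t$ or of $G_t\setminus B_{\rho+1}(x)$ which meets $B_{\rho+2}(x)$ lies in $B_M(x)$.
\end{enumerate}
Given $\delta>0$, choose $\rho$ and then $M>\rho+2$ so that a cell is regular with probability at least $1-\delta$. For cells $x,y,z$ at mutual distances greater than $3M$, set
\[A(x;y,z):=\{B_\rho(y)\lr B_\rho(z)\text{ in }B_\rho(x)^c\},\qquad q_u(x;y,z):=1-\bbP_u\big(A(x;y,z)\big).\]
Let $\Sigma_u$ be the sum of $q_u$ over the three cyclic permutations of $(x,y,z)$.

Suppose that $x,y,z$ are regular. The graph $G_t\setminus B_{\rho+1}(x)$ has exactly two infinite clusters, which we call the \emph{sides} of $x$. By (b) at $y$ and (c) at $x$, the vertices of $\cI$ in $B_{\rho+1}(y)$ all lie on one side of $x$. The same holds for $z$. Let $x',y',z'$ be regular cells, equal or adjacent to $x,y,z$ respectively. By (a), the two sides of $x$ lie in different clusters of $G_t\setminus B_\rho(x')$. By (c), any path from $B_\rho(y')$ to $B_\rho(z')$ lies in $\cI$. Therefore $A(x';y',z')$ holds for $G_t$ if and only if $y$ and $z$ are on the same side of $x$. It follows that
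\begin{equation}\label{eq:move}
q_t\text{ changes by at most $4\delta$ when one of its arguments moves to an adjacent cell.}
\end{equation}

For regular $x,y,z$, at least one of the three cyclic events fails in $G_t$. Otherwise, let $U_x$ be the side of $x$ opposite to $y$ and $z$, and define $U_y,U_z$ similarly. These are infinite clusters of $G_t\setminus B_{\rho+1}(\{x,y,z\})$. They are distinct, since each is joined by an edge to its own box and not to the other two. This contradicts Lemma~\ref{lem:BK}.

For regular $x,y,z$, at most one of the three events fails in $G_{t/2}$. Indeed, by (a) there is a path of $G_{t/2}$ from $B_\rho(z)$ to $B_\rho(\{x,y\})$. Stopped at its first visit to this set, it realizes $A(x;y,z)$ or $A(y;z,x)$. The other pairs of events are treated likewise.

We have shown that
\begin{equation}\label{eq:sum}
1-3\delta\le\Sigma_t\le\Sigma_{t/2}\le1+6\delta.
\end{equation}
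Since $q_{t/2}\ge q_t$, this gives $q_{t/2}-q_t\le9\delta$ for every triple. Integrating \eqref{eq:russo} over $[t/2,t]$ in finite volume and passing to the limit, we also get
\[q_{t/2}-q_t\ge c\,q_t(1-q_{t/2}),\qquad c=c(d,t).\]
Hence $q_t(1-q_t)\le C\delta$, with $C$ independent of $\delta$. For small $\delta$, every value of $q_t$ lies in $[0,\frac1{10}]\cup[\frac9{10},1]$, and by \eqref{eq:move} a single move cannot change the interval. As $d\ge2$, a widely spaced triple can be brought to each of its cyclic permutations by such moves, keeping all distances above $3M$. So $\Sigma_t\le\frac3{10}$ or $\Sigma_t\ge\frac{27}{10}$, which contradicts \eqref{eq:sum}.
\end{proof}

\begin{Lemma}[Deleting a few cells]\label{lem:delete}
For $t\in(0,1)$ and $\kappa\ge1$ there is $\rho$ such that
\[\bbP_t(B_\rho\lr\infty\text{ in }F^c)\ge1/2\qquad\text{for all $F\subset\Z^d$ with }|F|\le\kappa.\]
\end{Lemma}
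\begin{proof}
Fix $\rho_0$ with $\bbP_t(B_{\rho_0}\lr\infty)\ge3/4$. By Lemma~\ref{lem:oneend}, for each $n$ there is $g(n)>n$ such that the following event has probability at least $1-1/(4\kappa)$: any two vertices in $B_{n+1}\setminus B_n$ which are connected to $B_{g(n)}^c$ in $B_n^c$ are connected to each other in $B_{g(n)}\setminus B_n$.

Start with $n=0$ and with $F$ as the set of centres. As long as two centres are within distance $2g(n)$, discard one of them and replace $n$ by $3g(n)$. This ends with $F\subset\bigcup_iB_n(z_i)$, where the boxes $B_{g(n)}(z_i)$ are disjoint and $n$ is bounded independently of $F$. For $\rho$ large, $B_\rho$ contains a translate of $B_{\rho_0}$ which avoids all these boxes. With probability at least $1/2$, an infinite path starts in this translate and the above event holds around every $z_i$. We then reroute the path around each $B_n(z_i)$ in turn, from the vertex preceding its first visit to the vertex following its last visit.
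\end{proof}

We use Bourgain's theorem \cite{Bou} in the following form.

\begin{Theorem}[Bourgain]\label{th:bourgain}
For all $M,\alpha>0$ there are $k\ge1$ and $\tau\in(0,1)$ with the following property. Let $A$ be an event depending on finitely many i.i.d.\ variables $(Y_v)$, with total influence at most $M$ and $\bbP(A)(1-\bbP(A))\ge\alpha$. Then
\[\bbE\Big[\max_{|J|\le k}\big|\bbP(A|Y_J)-\bbP(A)\big|\Big]\ge\tau.\]
\end{Theorem}

For finite alphabets this follows from \cite[Theorem 10.47]{OD}, applied to $f=2\cdot\mathbf 1_A-1$ with $\epsilon=\alpha$. That theorem states that, up to total squared $L^2$-weight $2\alpha$, the orthogonal components $f^{=J}(y)$ are carried by a $y$-dependent family of $e^{O(k^2)}$ sets $J$ of size at most $k$, where $k=\lceil4M/\alpha\rceil$. It remains to note that $\Var f\ge4\alpha$, and that for $J\ne\emptyset$ the component $f^{=J}$ is an alternating sum of the functions $\bbE[f|Y_{J'}]-\bbE f$, $J'\subset J$. The constants do not depend on the alphabet. The general case follows by approximating $A$ with events measurable with respect to finite partitions.

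From now on, under $\bbP_u$ there is also an independent Bernoulli$(\eta u)$ set $\chi$ of \emph{marked} cells, where $\eta\in(0,1)$ is fixed. Marks will be the places where the exploration of Section~\ref{sec:explore} can bridge a gap.

\begin{Lemma}[Robust connections are likely]\label{lem:robust}
Let $0<t_0<t_1<1$ and $a,\delta>0$. There is $\kappa$ such that the following holds for all finite $W$ and all $S,T\subset W$. Set $A_F:=\{S\lr T\cap\chi\text{ in }W\setminus F\}$. If $\bbP_{t_0}(A_F)\ge a$ whenever $|F|\le\kappa$, then $\bbP_{t_1}(A_\emptyset)\ge1-\delta$.
\end{Lemma}
\begin{proof}
Include the mark of $v$ in $Y_v$, and let $A^{+E}$ now mean that the cells of $E$ are made both hubs and marked. Lemma~\ref{lem:hubs}(i) holds for the events $A_F$ with the same proof. So does \eqref{eq:russo} for $u\ge t_0$, with a constant $C_0=C_0(d,t_0,\eta)$: we switch on hubs and marks one at a time, and each mark contributes $\eta$ times its pivotal probability to the derivative.

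Take $k,\tau$ from Theorem~\ref{th:bourgain} with $M:=C_0/(t_1-t_0)$ and $\alpha:=a\delta$. Set
\[k':=3^dk,\qquad \tau':=(\eta t_0^2)^{k'}\tau,\qquad \kappa:=2k'/\tau'.\]
Suppose that the hypothesis holds but $\bbP_{t_1}(A_\emptyset)<1-\delta$. Consider
\[g(u):=\min_{F\subset W}\Big(\bbP_u(A_F)+\frac{|F|}\kappa\Big).\]
This is a minimum of finitely many polynomials, with values in $[0,1]$. Hence there are $u\in(t_0,t_1)$ and a minimizer $F$ at $u$ such that
\[\frac d{du}\bbP_u(A_F)=g'(u)\le\frac1{t_1-t_0}.\]
Thus $I_u(A_F)\le M$. Moreover $|F|\le\kappa$, so $a\le\bbP_u(A_F)\le1-\delta$. By Theorem~\ref{th:bourgain} there is a deterministic set $J$ with $|J|\le k$ and $\|\bbP_u(A_F|Y_J)-\bbP_u(A_F)\|_\infty\ge\tau$.

Let $E:=B_1(J)$, so that $|E|\le k'$. The event $A_{F\cup E}$ does not depend on $Y_J$. Together with Lemma~\ref{lem:hubs}(i), this gives
\[\bbP_u(A_{F\cup E})\le\bbP_u(A_F|Y_J)\le\bbP_u(A_F^{+E})\qquad\text{a.s.}\]
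Hence $A_F^{+E}\setminus A_{F\cup E}$ has probability at least $\tau$. This event does not depend on the hubs and marks in $E$. If it holds and all cells of $E$ are marked hubs, then $A_F\setminus A_{F\cup E}$ holds. Therefore
\[\bbP_u(A_F)-\bbP_u(A_{F\cup E})\ge\tau'>|E|/\kappa.\]
So $F\cup(E\cap W)$ does strictly better than the minimizer $F$, a contradiction.
\end{proof}

\begin{Proposition}[Substitute for the square-root trick]\label{prop:sqrt}
For $t,\eta,\delta\in(0,1)$ there is $\rho$ with the following property. Let $W\supset B_\rho(v)$ be finite, and let $L,R\subset W$ be such that every cell of $W$ adjacent to $W^c$ lies in $L\cup R$. Then
\[\max_{T\in\{L,R\}}\bbP_t\big(B_\rho(v)\lr T\cap\chi\text{ in }W\big)\ge1-\delta.\]
\end{Proposition}
\begin{proof}
Take $\kappa$ from Lemma~\ref{lem:robust} with $t_0:=t/2$, $t_1:=t$ and $a:=\eta t_0/4$. Take $\rho$ from Lemma~\ref{lem:delete} for $t_0$ and $2\kappa$. Suppose that the conclusion fails. Applying Lemma~\ref{lem:robust} twice, we find $F$ with $|F|\le2\kappa$ such that
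\[\bbP_{t_0}\big(B_\rho(v)\lr T\cap\chi\text{ in }W\setminus F\big)<a\qquad\text{for }T=L\text{ and }T=R.\]
Marks are independent of the graph, so each of these probabilities is less than $1/4$ when $T\cap\chi$ is replaced by $T$. But an infinite path from $B_\rho(v)$ visits $L\cup R$ before it leaves $W$. This contradicts Lemma~\ref{lem:delete}.
\end{proof}

\section{Exploration process and merging of clusters}\label{sec:explore}
For finite $S\subset\Z^d$, let $\Phi(S)$ be the maximum, over the coordinate axes, of the number of lattice lines parallel to the axis which meet $S$. Let $\Psi_t(S)$ be the number of cells of $B_9(S)$ visited by infinite clusters of $G_t\setminus B_3(S)$.

\subsection{Exploration process}
The next statement is the analogue of the key proposition of \cite{DERST}.

\begin{Proposition}[Many contacts]\label{prop:contacts}
For $t\in(0,1)$ and $\delta\in(0,\frac12)$ there is $c>0$ such that, for all finite $S$ and all integers $1\le n\le c\,\Phi(S)$,
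\[\bbP\big(\Psi_t(S)\ge n\big)\ge\tfrac12(1-2\delta)^n.\]
\end{Proposition}
\begin{proof}
\emph{Set-up.} The hubs of $G_t$ contain the union of three independent Bernoulli$(t/3)$ sets. Applying Lemma~\ref{lem:split} to the last two, we may assume that the hubs contain
\[\Gamma\cup B_4(\chi)\cup B_{\rho+5}(\zeta),\]
where $\Gamma,\chi,\zeta$ are independent Bernoulli sets of densities $t/3$, $\eta$ and $\eta'$. The order of choices is as follows. The density $\eta$ depends only on $t$ and $d$. Then $\rho$ is given by Proposition~\ref{prop:sqrt} for $t/3,\eta,\delta$; that proposition remains true when the density of marks is raised to $\eta$. Finally $\eta'$ depends on $\rho$. Let $H$ be the graph $G$ with hubs $\Gamma$.

Take $\Phi(S)$ parallel lattice lines meeting $S$. On each of them, call \emph{ray} the half-line which follows the last cell of $B_5(S)$. Let $K_0$ be the complement of a large box containing $B_{10}(S)$. We treat the rays in turn, and maintain a set $K\supset K_0$, disjoint from $B_5(S)$ and initially equal to $K_0$, such that
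\begin{enumerate}[label=(\alph*)]
\item each cell of $K\setminus K_0$ contains a vertex connected to $K_0$ in $G_t\setminus B_3(S)$;
\item $X$ and $\Gamma$ have been revealed only in $B_2(K)$, $\chi$ only in $K$, and $\zeta$ only on the rays already treated.
\end{enumerate}
We stop as soon as $|K\cap B_9(S)|\ge n$.

\emph{Choosing a cell.} Given $K$, set
\[W:=\big(B_5(S)\cup B_3(K)\big)^c,\qquad L:=W\cap B_6(S),\qquad R:=W\cap B_4(K).\]
The set $W$ is finite. By (b), conditionally on the past, $(H|W,\chi\cap W)$ has its original law. For $v\in W$, let $\tilde B_j(v)$ be the set of cells reached from $v$ by a chain in $W$ of at most $j$ steps. Say that $v$ has \emph{type} $T\in\{L,R\}$ if $\tilde B_\rho(v)$ meets $T$, or if $\tilde B_\rho(v)\lr T\cap\chi$ in $H|W$ with probability at least $1-\delta$. Every $v\in W$ has at least one type. Indeed, if $\tilde B_\rho(v)$ misses $L\cup R$, then it equals $B_\rho(v)$ and Proposition~\ref{prop:sqrt} applies.

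Consider the next ray. If its first cell lies in $B_3(K)$, we skip it. Otherwise we follow it until just before it leaves $W$. This portion starts in $L$ and ends in $R$. Let $v$ be its last cell of type $L$. Then $v$ or its successor has type $R$. Set $\tilde B:=\tilde B_{\rho+1}(v)$, and reveal whether $v\in\zeta$. If $v\notin\zeta$, we go to the next ray.

\emph{Exploring from a seed.} If $v\in\zeta$, let $K'$ consist of $\tilde B$ and of the cells visited by the clusters of $H|W$ which meet $\tilde B$. To find $K'$ it is enough to reveal $X$ and $\Gamma$ in $B_2(K')$. We also reveal $\chi$ in $K'$. The exploration \emph{succeeds} if $\tilde B\cup(K'\cap\chi)$ meets both $L$ and $R$. By the choice of $v$, this has conditional probability at least $1-2\delta$. If it fails, we abandon the process. If it succeeds, we replace $K$ by $K\cup K'$.

A success preserves (b), and it adds to $K$ a new cell of $L\subset B_9(S)$. Let us check (a). The cells of $\tilde B$ are hubs, so they and all the explored clusters are connected to one another in $G_t|W$. Take $w\in R$ lying in $\tilde B$ or in $K'\cap\chi$. In both cases all cells of $B_4(w)$ are hubs. They contain a chain of four steps from $w$ to a cell of the old set $K$. The ends of this chain are outside $B_5(S)$, so the chain avoids $B_3(S)$. This proves (a).

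\emph{Counting.} While $|K\cap B_9(S)|<n$, at most $7^dn$ rays are skipped. If $c$ is small, at least $m:=\lceil2n/\eta'\rceil$ other rays are available. The rays are disjoint, so the answers about $\zeta$ may be read successively from an i.i.d.\ sequence independent of $(X,\Gamma,\chi)$. With probability at least $1/2$, the first $m$ answers include $n$ positive ones. Condition on such a sequence. At most $n$ explorations are made, so none of them fails with probability at least $(1-2\delta)^n$. In that case the process ends with $|K\cap B_9(S)|\ge n$.

By (a), with probability at least $\frac12(1-2\delta)^n$, there are $n$ cells of $B_9(S)$ connected to $K_0$ in $G_t\setminus B_3(S)$. As the box $K_0^c$ grows, these events decrease to $\{\Psi_t(S)\ge n\}$.
\end{proof}

\subsection{Finite clusters}
\begin{Proposition}\label{prop:finite}
For $t\in(0,1)$ there are $c,C>0$ with the following property. Let $S_0\subset\Z^d$ be finite, and let $\cS$ consist of $S_0$ and of the cells visited by the clusters of $G_t$ which meet $S_0$. Then
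\[\bbP\big(|\cS|<\infty,\ \Phi(\cS)\ge m\big)\le Ce^{-cm},\qquad m\ge1.\]
\end{Proposition}
\begin{proof}
We bound $\pi_n:=\bbP(|\cS|<\infty,\ \Psi_{t/2}(\cS)\ge n)$ in two ways. The hubs of $G_t$ are those of $G_{t/2}$ together with an independent Bernoulli set. By Lemma~\ref{lem:split}, write the latter as $\Gamma\cup B_9(\chi)$, where $\chi$ has density $\eta=\eta(d,t)$. Let $Z$ be the set of cells within distance $9$ of a cell visited by the infinite cluster of $G_{t/2}$. Define $\cS'$ like $\cS$, but with $\chi\setminus Z$ in place of $\chi$.

All hubs of $B_9(\chi\cap Z)$ belong to the infinite cluster of $G_t$. So, if $\cS$ is finite, then $\cS=\cS'$ and $\cS'\cap Z\cap\chi=\emptyset$. If also $\Psi_{t/2}(\cS)\ge n$, then $|\cS'\cap Z|\ge19^{-d}n$. Given $G_{t/2}$, the sets $\cS'$ and $\chi\cap Z$ are independent. Therefore
\[\pi_n\le(1-\eta)^{19^{-d}n}.\]

On the other hand, the event $\{\cS=S\}$ is determined by $G_t|B_1(S)$, hence by the field and the hubs in $B_2(S)$. It is independent of $\Psi_{t/2}(S)$. Summing over $S$ and using Proposition~\ref{prop:contacts}, we get for $n=\lfloor c(\delta)m\rfloor$ that
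\[\pi_n\ge\tfrac12(1-2\delta)^n\,\bbP\big(|\cS|<\infty,\ \Phi(\cS)\ge m\big).\]
It remains to choose $\delta$ with $1-2\delta>(1-\eta)^{19^{-d}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Take $S_0=\{0\}$. Then $\cS$ is connected by chains, so $\Phi(\cS)\ge\diam\cS$ because $d\ge2$. By the Loomis--Whitney inequality, $\Phi(\cS)\ge|\cS|^{(d-1)/d}$.
\end{proof}

\subsection{Merging}
\begin{Proposition}[Local uniqueness after sprinkling]\label{prop:merge}
Let $0<t<t'<1$, couple $G_t\subset G_{t'}$, and let $\cI$ be the infinite cluster of $G_t$. With probability tending to $1$ as $N\to\infty$, all vertices of $\cI$ in $B_{3N}$ are connected to one another in $G_{t'}|B_{4N}$.
\end{Proposition}
\begin{proof}
Set $\ell:=\lceil\sqrt{\log N}\rceil$ and $m:=\lceil\log N\rceil$. Tile $\Z^d$ by the \emph{blocks} $B_\ell((2\ell+1)z)$, identified with their indices $z\in\Z^d$. A block is \emph{bad} if it contains no vertex of $\cI$. Let $\mathcal D$ be the event that no chain of bad blocks starts at a block meeting $B_{4N}$ and reaches index distance $m$ from it.

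If such a chain starts at $z$, then $B_m(z)$ contains $m$ bad indices whose $i$-th coordinates are distinct, for some $i$. The union $S_0$ of these blocks misses $\cI$, and $\Phi(S_0)\ge m\ell$. By Proposition~\ref{prop:finite},
\[\bbP(\mathcal D^c)\le CN^d(2m+1)^{dm}e^{-cm\ell}\longrightarrow0.\]
Fix a realization of $G_t$ in $\mathcal D$ with at most $N^{d+1}$ vertices in $B_{4N}$. The extra hubs of $G_{t'}$ come from an independent Bernoulli$(\e)$ set, for some $\e>0$.

Let $j$ be such that the blocks with index in $B_{j+m+1}$ lie in $B_{4N}$. Add to $B_j$ all indices linked to it by a chain of bad indices. Consider the indices outside the resulting set which are adjacent to it and linked to infinity outside it. They are not bad, they lie in $B_{j+m+1}\setminus B_j$, and they meet every chain from $B_j$ to infinity. They also form a connected set, by \cite[Lemma 2]{Ti} applied to $\Z^d$ with $\ell^\infty$-adjacency, whose cycle space is generated by triangles. We call such a set of blocks a \emph{surface}. Let $V_i:=B_{4N-i\lfloor\sqrt N\rfloor}$ for $0\le i\le(\log N)^2$. For large $N$, each $V_i\setminus V_{i+1}$ contains $N^{1/3}$ disjoint surfaces separating $V_{i+1}$ from $V_i^c$.

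Let $H_i$ be $G_t|B_{4N}$ together with the extra hubs in $B_{4N}\setminus V_i$. An \emph{$i$-class} is a cluster of $H_i$ containing a vertex of $\cI$ in $V_i$. It is \emph{deep} if it contains a vertex of $\cI$ in $V_{i+1}$. Let $n_i$ be the number of $i$-classes. Every block of a surface in $V_i\setminus V_{i+1}$ is visited by an $i$-class, and every deep $i$-class visits every such surface.

Condition on $H_i$, and suppose that there are at least two deep $i$-classes. Fix one of them. As surfaces are connected, each surface has two equal or adjacent blocks, one visited by this class and the other by a different $i$-class. A chain of at most $4\ell+2$ hubs inside these blocks would join the two classes. Hence the probability that our class is not joined in $H_{i+1}$ to another $i$-class is at most
\[(1-\e^{4\ell+2})^{N^{1/3}}\le\exp(-N^{1/4}).\]
Every $(i+1)$-class contains a deep $i$-class. By a union bound, with probability tending to $1$ we have $n_{i+1}\le\max(1,n_i/2)$ for all $i$. Since $n_0\le N^{d+1}$, we get $n_i\le1$ for some $i=O(\log N)$. For this $i$ we have $V_i\supset B_{3N}$.
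\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}
Now let $G=G(X)$ be an arbitrary medium. We start with a Poincar\'e inequality, proved by the usual bisection method (cf.\ \cite{Ma}).

\begin{Lemma}[Poincar\'e inequality]\label{lem:poincare}
There is $k$ such that the following holds. Let $\Lambda,\Delta$ be finite and disjoint, with $\diam\Lambda\le n$ and $n\ge1$. Then a.s.\ the measure $\nu:=\cL(X_\Lambda|X_\Delta)$ satisfies, for all bounded measurable $f$,
\[\Var_\nu(f)\le n^{6d}\sum_{v\in\Lambda}\nu\big[\Var_\nu(f\,|\,X_{\Lambda\setminus B_k(v)})\big].\]
\end{Lemma}
\begin{proof}
Suppose that $\diam\Lambda>k\ge2$. Let $\Lambda_1$ and $\Lambda_2$ be the parts of $\Lambda$ in the lower and upper two thirds of its widest direction. If $k$ is large, \eqref{eq:mix} shows that under $\nu$ the joint law of $X_{\Lambda\setminus\Lambda_1}$ and $X_{\Lambda\setminus\Lambda_2}$ is at least half the product of the marginals. Setting $f_i:=\nu[f|X_{\Lambda\setminus\Lambda_i}]$, we get $\Var_\nu(f_1)\le2\nu[(f_1-f_2)^2]$. Hence
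\[\Var_\nu(f)=\nu[(f-f_1)^2]+\Var_\nu(f_1)\le5\sum_{i=1,2}\nu\big[\Var_\nu(f|X_{\Lambda\setminus\Lambda_i})\big].\]
Apply the same bound to the conditional variances on the right, and iterate. After at most $d\log_{3/2}n$ rounds every piece has diameter at most $k$. The term of such a piece is at most the term of $B_k(v)$, for any $v$ in the piece. Finally $10^{d\log_{3/2}n}\le n^{6d}$.
\end{proof}

Given $m$, tile $\Z^d$ by the blocks $mz+\{0,\dots,m-1\}^d$. Give such a block the colour $z\bmod2$, and order the $2^d$ colours. The \emph{parents} of a block are the adjacent blocks of lower colour; ancestors and descendants are defined accordingly. We construct a field $\tilde X$ colour by colour. Each block $b$ is sampled from the kernel
\[\pi_b:=\cL(X_b\,|\,X\text{ on the parents of }b),\]
evaluated at the values already sampled, using an independent uniform variable. The ancestors of a block lie within distance $2^dm$ of it. So $\tilde X$ is a finite-range function of i.i.d.\ variables, which we choose to commute with the translations of $2m\Z^d$.

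List a finite family of blocks, closed under taking parents, in order of non-decreasing colour. An earlier block is either a parent of a given block or at distance more than $m$ from it. Set $\delta:=2m^d\psi(m)$. By \eqref{eq:mix},
\begin{equation}\label{eq:kernel}
\cL(X_b\,|\,X\text{ on all earlier blocks})\ \text{ and }\ \pi_b\ \text{ are $\delta$-close.}
\end{equation}
On a family of $q$ blocks, the laws of $X$ and $\tilde X$ are thus $q\delta$-close. In particular, for large $m$, the graph $\tilde G:=G(\tilde X)$ is an elementary medium with respect to larger cells. We write $\tilde G_u$ for this graph with hubs in the \emph{original} cells.

\begin{Lemma}[Approximation]\label{lem:approx}
Let $s\in(0,\frac12)$. If $m$ is large, then for all connection events $A$ and all $u\in[s,1-s)$,
\[\bbP(G_u\in A)\le\bbP(\tilde G_{u+s}\in A),\qquad\bbP(\tilde G_u\in A)\le\bbP(G_{u+s}\in A).\]
\end{Lemma}
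\begin{proof}
Constants in this proof do not depend on $m$ or $A$. Take a family $b_1,\dots,b_q$ as above, covering the cells on which $A$ depends. Let $\mu_i$ be the law under which the first $i$ blocks are distributed as in $X$ and the others are sampled from the kernels $\pi_b$. So $\mu_0$ is the law of $\tilde X$ and $\mu_q$ is that of $X$. Hubs are independent, with arbitrary probabilities in $[s,1)$.

Fix $i$. Let $\Lambda$ be the union of $b_i$ and its descendants in the family, and $\Delta$ the union of the ancestors of these blocks which are not in $\Lambda$. Both consist of at most $C$ blocks, and $\diam\Lambda\le Cm$. The kernels of the blocks outside $\Lambda$ do not involve $\Lambda$. Hence $\mu_{i-1}$ and $\mu_i$ have the same marginal outside $\Lambda$. Given the field there, the conditional law in $\Lambda$ under $\mu_{i-1}$ is
\[\prod_{b\subset\Lambda}\pi_b=\cL(\tilde X_\Lambda|\tilde X_\Delta),\]
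and under $\mu_i$ it is $\delta$-close to this by \eqref{eq:kernel}. The family $\Lambda\cup\Delta$ is closed under taking parents. So both conditional laws are $C\delta$-close to $\nu:=\cL(X_\Lambda|X_\Delta)$.

Fix the hubs and the field outside $\Lambda$, and let $f:=\mathbf 1_A$. The two conditional expectations of $f$ differ by at most
\[C\delta\,\nu\big[|f-\nu[f]|\big]=2C\delta\Var_\nu(f)\le C'\delta m^{6d}\sum_{v\in\Lambda}\nu\big(A^{+B_{k+1}(v)}\setminus A\big),\]
by Lemmas~\ref{lem:poincare} and~\ref{lem:hubs}(i). Let $\mu$ be any convex combination of $\mu_{i-1}$ and $\mu_i$. Its conditional law in $\Lambda$ is at least $\nu/2$. Averaging and using Lemma~\ref{lem:hubs}(ii), we obtain
\begin{equation}\label{eq:interp}
|\mu_i(A)-\mu_{i-1}(A)|\le\e_m\sum_{v\in B_{k+1}(\Lambda)}\mu(v\text{ is pivotal}),\qquad\e_m:=Cm^{7d}\psi(m).
\end{equation}

Now pass linearly from $\mu_{i-1}$ to $\mu_i$, or from $\mu_i$ to $\mu_{i-1}$, in unit time. Meanwhile raise the hub probabilities in $B_{k+1}(\Lambda)$ at speed $\e_m$. By \eqref{eq:interp} and Russo's formula, the probability of $A$ does not decrease. Do this for all $i$, in increasing or decreasing order. For $m>k$, each cell is involved for at most $C$ values of $i$. Its hub probability thus increases by at most $C\e_m$, which is less than $s$ for large $m$.
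\end{proof}

The next bound will also be needed for hard spheres. There it matters that its right-hand side does not depend on $t$.

\begin{Proposition}\label{prop:FS}
Let $G$ be a percolating medium. For all $t\in(0,1)$, $\rho\ge1$ and $i\le d$,
\[\liminf_{N\to\infty}\bbP\big(B_\rho\lr B_\rho(Ne_i)\text{ in }G_t|B_{4N}\big)\ge1-2\,\bbP(B_\rho\nlr\infty\text{ in }G).\]
\end{Proposition}
\begin{proof}
Apply Lemma~\ref{lem:approx} with $s:=t/4$, and set $H:=\tilde G_{2s}$. Since $\{B_\rho\lr\infty\}$ is a decreasing limit of connection events,
\[\bbP(B_\rho\lr\infty\text{ in }H)\ge\bbP(B_\rho\lr\infty\text{ in }G).\]
So $H$ is a percolating elementary medium with respect to cells of some side $L$. A hub in one of these large cells is emulated by filling the $3^d$ surrounding large cells with original hubs. By Lemma~\ref{lem:split}, $\tilde G_{3s}$ thus emulates a sprinkling of $H$ in the large cells, with $\iota$ equal to the identity on $H$. Apply Proposition~\ref{prop:merge} to $H$ at scale $\lceil N/(2L)\rceil$. With probability tending to $1$, all vertices in $B_{N+\rho}$ of infinite clusters of $H$ are connected to one another in $\tilde G_{3s}|B_{4N}$. This proves the bound for $\tilde G_{3s}$, as the last display also holds for $B_\rho(Ne_i)$. Lemma~\ref{lem:approx} transfers it to $G_t$.
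\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The medium $G_t$ has a unique infinite cluster by Lemma~\ref{lem:BK}. It satisfies \eqref{eq:FS} by Proposition~\ref{prop:FS}. Apply Proposition~\ref{prop:renorm}.
\end{proof}

\section{Proof of Theorem~\ref{th:hs}}\label{sec:hs}
Fix $r_c<r<r'$; in particular $r>1$. We show that $G^{r'}$ is a conductor. In this section $|\cdot|$ is the Euclidean norm, cells have side $\lceil r'\rceil$, and $B_n$ refers to these cells.

\subsection{Mixing}
Let $X_v$ be the restriction of $\xi$ to the cell $v$, translated to the origin. Michelen and Perkins \cite[Theorem 2]{MP} prove the following for $\lambda<e/v_d$. Consider two hard-sphere measures with position-dependent activities bounded by $\lambda$, which agree within distance $n$ of a bounded set $U$. Then their projections on $U$ are at total variation distance at most $C\,\mathrm{Vol}(U)e^{-cn}$. Conditioning on the configuration in a region amounts to setting the activity to zero in that region and near its points, so the bound applies to conditional laws of $\xi$.

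Let $W\not\ni0$ be a finite set of cells. Let $j(\alpha|\omega)$ be the density of $X_0$ with respect to the unit Poisson process, given that $\xi$ equals $\omega$ in $W$. The Gibbs property gives
\[j(\alpha\cup\{x\}|\omega)=\lambda\,p_x(\alpha,\omega)\,j(\alpha|\omega),\]
where $p_x(\alpha,\omega)$ is the conditional probability, given $\alpha$ and $\omega$, that no point of $\xi$ is within distance $1$ of $x$. This probability vanishes if $\alpha\cup\omega$ contains such a point. Otherwise it is at least $e^{-\lambda v_d}$, by Poisson domination. For large $n$, changing $\omega$ outside $B_n$ therefore multiplies it by $1+O(e^{-cn})$. A cell contains a bounded number of points, so the same is true of $j(\alpha|\omega)/j(\emptyset|\omega)$ and, after normalization, of $j(\alpha|\omega)$. Averaging over the part of $\omega$ outside $B_n$ gives Assumption~\ref{ass}. Thus $G^r$ and $G^{r'}$ are media.

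\subsection{Local modifications}
Let $u\in[\frac14,\frac34]$, $s\in[0,\frac12]$ and $\Delta\subset d^{-1}\Z^d$. We define an auxiliary graph $H_{u,s}$, with law $\bbP_{u,s}$. Its vertices are the points of $\xi$ together with \emph{dopants}: each site of $\Delta$ carries a dopant with probability $s$, independently of everything else. Vertices at distance at most $r$ are joined. A pair of vertices at distance in $(r,r')$ is called \emph{optional}, and is joined independently with probability $u$. Note that $H_{u,0}$ is a medium contained in $G^{r'}$.

Set $\sigma:=(r+r')/2$ and $\gamma:=(r'-r)/10$.

\begin{Lemma}[Joining two points]\label{lem:geom}
There is $R_0>r'$ with the following property. Let $O$ be an open ball of radius $R\ge R_0$. Let $P$ be a locally finite set with $P\cap O=\{a,b\}$, where $a$ and $b$ are at distance less than $r'$ from $P\setminus O$. Then there is a finite, possibly empty, set $Z\subset O$ such that
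\begin{enumerate}
\item each point of $Z$ is at distance at least $\sigma-\gamma$ from $P$ and from the rest of $Z$, and at least $\gamma$ from $O^c$;
\item a sequence of points of $P\cup Z$ leads from $a$ to $b$, in which every step has an endpoint in $O$ and length less than $r'$, and every step involving $Z$ has length $\sigma$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $o$ be the centre of $O$, and suppose that $|a-o|\le|b-o|$. Take $a^-\in P\setminus O$ with $|a-a^-|<r'$. If $b$ is at distance less than $r'$ from $a$ or from $a^-$, take $Z=\emptyset$. Otherwise we construct $Z$ in a plane through $a,b,o$. We shall use that
\begin{equation}\label{eq:sixty}
|x-y|^2\ge|x||y|\quad\text{if the vectors $x,y$ make an angle of at least }60^\circ.
\end{equation}
Since $a$ is a point of $P$ closest to $o$, the point of $[a,o]$ at distance $h$ from $a$ is at distance at least $h$ from $P$. The difficulty is to get away from $b$.

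This step only involves points within distance $10^4\sigma$ of $b$. We compute as if the sphere through $b$ centred at $o$ were a hyperplane. The resulting errors in the lower bounds tend to $0$ as $R_0\to\infty$, and are absorbed by $\gamma$. Put the origin at $b$ and let $\mathbf n$ be the inward normal. All points of $P\setminus\{a,b\}$ make an angle of at least $90^\circ$ with $\mathbf n$. If $|a|>10^3\sigma$, then $a$ plays no role in this step. Otherwise, note that $aa^-$ is the shortest side of the triangle $aba^-$, so the angle at $b$ is less than $60^\circ$. Hence the angle between $a$ and $\mathbf n$ lies in $[30^\circ,90^\circ]$, and $a$ is at distance at least $r'/2$ from the line $\R\mathbf n$.

Let $\mathbf e$ be the unit vector obtained by tilting $\mathbf n$ by $30^\circ$ away from $a$. It makes an angle of at least $60^\circ$ with all the points of $P\setminus\{b\}$ under consideration. Let $P_0:=\{y\in P:|y|<r'\}$, and let $h_0\in[\sigma,3\sigma]$ be the largest $h$ such that $h\mathbf e$ is at distance exactly $\sigma$ from $P_0$. For $h_0\le h\le h_0+100\sigma$, the point $h\mathbf e$ is at distance at least $\sigma$ from $P_0$. By \eqref{eq:sixty}, it is at distance at least $\sigma$ from $P\setminus P_0$. It is also at distance at least $r'/2+h/2\ge\sigma$ from $[a,o]$.

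Put in $Z$ the points $(h_0+j\sigma)\mathbf e$, $0\le j\le100$. Continue with $100$ steps of length $\sigma$ towards $o$, ending at a point $q$. From $a$, take steps of length $\sigma$ towards $o$, up to a point $p$ with $\big||p-o|-|q-o|\big|\le\sigma$. The two radial pieces are at distance at least $40\sigma$ from each other.

Finally, join $p$ to $q$ by a zigzag of $n$ steps of length $\sigma$, where $n$ is even and $|p-q|\le n\sigma<|p-q|+2\sigma$. Its even vertices are equally spaced on $[p,q]$. Its steps make angles less than $20^\circ$ with this segment, so non-consecutive vertices are more than $\sigma$ apart. At each of its ends, the segment makes an angle of at least $85^\circ$ with the outward radial direction. By \eqref{eq:sixty}, the inner vertices of the zigzag are at distance at least $\sigma$ from the points of the two radial pieces. They are at distance at least $90\sigma$ from the tilted piece and from $P$. This gives (i). The sequence in (ii) goes from $a$ through $p$ and $q$ to $h_0\mathbf e$, then to a point of $P_0$, and then, if needed, to $b$.
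\end{proof}

Fix an open ball $O$ of radius $R\ge R_0$, and restrict $H_{u,s}$ to a region containing the $r'$-neighbourhood of $O$. Let $\cF$ be generated by all the vertices outside $O$ and the edges between them. Let $\mathsf S,\mathsf T$ be $\cF$-measurable sets of vertices outside $O$. Consider the events
\begin{align*}
\cP&:=\{\mathsf S\nlr\mathsf T,\text{ and each of them is connected to a vertex in }O\},\\
\cP'&:=\{\mathsf S\nlr\mathsf T,\text{ but joining some optional pair with a vertex in $O$ would connect them}\}.
\end{align*}

\begin{Lemma}[Surgery]\label{lem:surgery}
We have $\bbP_{u,s}(\cP)\le C\,\bbP_{u,s}(\cP')$, where $C$ depends only on $d,\lambda,r,r'$ and $R$.
\end{Lemma}
\begin{proof}
We transform a configuration of $\cP$ in three steps.
\begin{enumerate}[label=\arabic*.]
\item Take paths from $\mathsf S$ and from $\mathsf T$, stopped at their first vertices $a$ and $b$ in $O$. Delete all other vertices in $O$.
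\item Apply Lemma~\ref{lem:geom} to the set of remaining vertices. Insert one sphere anywhere within distance $\gamma$ of each point of $Z$, and leave all new optional pairs unjoined. Since $\sigma-3\gamma>r>1$, the hard-core condition holds and the new vertices are isolated. Since $\sigma+2\gamma<r'$, every step of the sequence in Lemma~\ref{lem:geom}(ii) is now an edge or an optional pair.
\item Join the optional pairs of this sequence one at a time, stopping just before $\mathsf S$ and $\mathsf T$ become connected.
\end{enumerate}
The result belongs to $\cP'$. Let us compare probabilities, given $\cF$. The spheres in $O$ have law proportional to $\sum_n\frac{\lambda^n}{n!}\,dx_1\cdots dx_n$, restricted to admissible configurations. The numbers of spheres in $O$, of sites of $\Delta$ in $O$, and of optional pairs with a vertex in $O$ are bounded by a constant.

In Step 1, integrating out the deleted spheres costs a factor at most $e^{\lambda\mathrm{Vol}(O)}$, and each site of $\Delta\cap O$ costs at most $1/(1-s)\le2$. In Step 2, the positions of the new spheres range over a set whose volume is bounded below. The new pairs are all unjoined with probability bounded below, and each outcome arises from boundedly many configurations. In Step 3 we switch boundedly many variables of parameter $u\in[\frac14,\frac34]$. By Fubini's theorem, each step loses at most a constant factor.
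\end{proof}

\subsection{Conclusion}
\emph{Uniqueness.} We count clusters, in the spirit of \cite{AKN}. Let $g(u)$ be the probability that some optional pair with a vertex in $Q_0$ has its ends in two distinct infinite clusters of $H_{u,0}$. Let $\mathcal K_n\le Cn^{d-1}$ be the number of clusters of $H_{u,0}|B_n$ which visit $B_n\setminus B_{n-1}$. Adding an edge never increases $\mathcal K_n$, and joining two distinct infinite clusters inside $B_n$ decreases it by one. By Russo's formula,
\[-\frac d{du}\bbE_{u,0}[\mathcal K_n]\ge cn^dg(u).\]
Integrating and letting $n\to\infty$, we find $u_*\in[\frac12,\frac34]$ with $g(u_*)=0$.

Suppose that $H_{u_*,0}$ has two infinite clusters with positive probability. Then two of them meet some fixed ball $O$ of radius at least $R_0$ with positive probability. Each contains an infinite cluster of the graph outside $O$. Enumerating the latter measurably, we find two of them, $\mathsf S$ and $\mathsf T$, for which $\cP$ has positive probability. By Lemma~\ref{lem:surgery} and stationarity, $g(u_*)>0$, a contradiction. So $H_{u_*,0}$ has at most one infinite cluster.

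\medskip
\noindent\emph{Removing the dopants.} Fix $\rho$ and $i$, take $N$ large, and let
\[A:=\{B_\rho\lr B_\rho(Ne_i)\text{ in }B_{5N}\}.\]
Let $\mathsf S,\mathsf T$ be the sets of vertices in $B_\rho$ and $B_\rho(Ne_i)$. Let $\Delta$ consist of the sites of $d^{-1}\Z^d$ in $B_{4N+1}$ at distance more than $R_0$ from these two boxes. If a site $x\in\Delta$ is empty and a dopant there would be pivotal for $A$, then $\cP$ holds for the ball of radius $R_0$ around $x$. Apply Lemma~\ref{lem:surgery} and sum over $x$. Each optional pair is counted a bounded number of times, so Russo's formula gives
\[\partial_s\bbP_{u,s}(A)\le C_1\,\partial_u\bbP_{u,s}(A),\]
with $C_1\ge1$ independent of $N$ and $\rho$. Integrating along a segment, we get
\begin{equation}\label{eq:AG}
\bbP_{u_*,0}(A)\ge\bbP_{1/2,0}(A)\ge\bbP_{1/4,s}(A),\qquad 0<s\le1/(4C_1).
\end{equation}

If all sites of $d^{-1}\Z^d$ in $B_1(v)$ carry dopants, then all vertices in $B_1(v)$ are connected to one another. As in the proof of Corollary~\ref{cor:lattice}, dopants of density $s$ therefore emulate the hubs of $(G^r)_t$, for some $t=t(s)>0$. Only $C_\rho$ sites of $B_{4N+1}$ were left out of $\Delta$, and they would all be empty with probability at least $1-C_\rho s$. Proposition~\ref{prop:FS} now yields
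\[\liminf_{N\to\infty}\bbP_{1/4,s}(A)\ge1-2\,\bbP(B_\rho\nlr\infty\text{ in }G^r)-C_\rho s.\]
Combine this with \eqref{eq:AG}, let $s\to0$, and then let $\rho\to\infty$. Since $G^r$ percolates, $H_{u_*,0}$ satisfies \eqref{eq:FS}. The medium $G^{r'}$ contains $H_{u_*,0}$, so it is a conductor by Proposition~\ref{prop:renorm}. \qed

\begin{thebibliography}{99}\small
\bibitem{AG} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. \textbf{63} (1991).
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman, \emph{Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation}, Comm. Math. Phys. \textbf{111} (1987).
\bibitem{AHL} V. Ambegaokar, B. I. Halperin and J. S. Langer, \emph{Hopping conductivity in disordered systems}, Phys. Rev. B \textbf{4} (1971).
\bibitem{Ar} D. Aristoff, \emph{Percolation of hard disks}, J. Appl. Probab. \textbf{51} (2014).
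\bibitem{BHS} I. Benjamini, O. H\"aggstr\"om and O. Schramm, \emph{On the effect of adding $\epsilon$-Bernoulli percolation to everywhere percolating subgraphs of $\Z^d$}, J. Math. Phys. \textbf{41} (2000).
\bibitem{BT} I. Benjamini and V. Tassion, \emph{Homogenization via sprinkling}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017).
\bibitem{Bod} T. Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields \textbf{132} (2005).
\bibitem{Bou} J. Bourgain, appendix to E. Friedgut, \emph{Sharp thresholds of graph properties, and the $k$-sat problem}, J. Amer. Math. Soc. \textbf{12} (1999).
\bibitem{BrKa} F. G. S. L. Brand\~ao and M. J. Kastoryano, \emph{Finite correlation length implies efficient preparation of quantum thermal states}, Comm. Math. Phys. \textbf{365} (2019).
\bibitem{BuKe} R. M. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989).
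\bibitem{CC} J. T. Chayes and L. Chayes, \emph{Bulk transport properties and exponent inequalities for random resistor and flow networks}, Comm. Math. Phys. \textbf{105} (1986).
\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, \emph{Supercritical percolation on graphs of polynomial growth}, Duke Math. J. \textbf{173} (2024).
\bibitem{DS} B. Dembin and F. Severo, \emph{Supercritical sharpness for Voronoi percolation}, arXiv preprint (2023).
\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov and V. Tassion, \emph{Supercritical sharpness of percolation}, arXiv:2603.03257.
\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo, \emph{Equality of critical parameters for percolation of Gaussian free field level sets}, Duke Math. J. \textbf{172} (2023).
\bibitem{Fa} A. Faggionato, \emph{Stochastic homogenization of random walks on point processes}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59} (2023).
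\bibitem{FH} A. Faggionato and I. Hartarsky, \emph{Crossings and diffusion in Poisson driven marked random connection models}, arXiv preprint (2025).
\bibitem{FPR} M. Franceschetti, M. D. Penrose and T. Rosoman, \emph{Strict inequalities of critical values in continuum percolation}, J. Stat. Phys. \textbf{142} (2011).
\bibitem{GM} G. R. Grimmett and J. M. Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A \textbf{430} (1990).
\bibitem{GPPS} T. S. Gunaratnam, C. Panagiotis, R. Panis and F. Severo, \emph{Supercritical sharpness for Ising double random currents}, arXiv:2610.20583.
\bibitem{HaMe} O. H\"aggstr\"om and P. Mester, \emph{Some two-dimensional finite energy percolation processes}, Electron. Commun. Probab. \textbf{14} (2009).
\bibitem{HeMo} O. Henry and P. M\"orters, \emph{Sharp phase transition for percolation with short-range dependencies}, arXiv:2607.14993.
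\bibitem{Hu} T. Hutchcroft, \emph{Transience and anchored isoperimetric dimension of supercritical percolation clusters}, Electron. J. Probab. \textbf{28} (2023).
\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. \textbf{25} (1997).
\bibitem{MT} S. Martineau and V. Tassion, \emph{Locality of percolation for Abelian Cayley graphs}, Ann. Probab. \textbf{45} (2017).
\bibitem{Ma} F. Martinelli, \emph{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math. \textbf{1717}, Springer, 1999.
\bibitem{MP} M. Michelen and W. Perkins, \emph{Strong spatial mixing for repulsive point processes}, J. Stat. Phys. \textbf{189} (2022), arXiv:2202.08753.
\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, \emph{The phase transition for planar Gaussian percolation models without FKG}, with an appendix by L. K\"ohler-Schindler, Ann. Probab. \textbf{51} (2023).
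\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.
\bibitem{Pe} M. D. Penrose, \emph{Supercritical phase of the random connection model}, arXiv:2508.11562.
\bibitem{Se} F. Severo, \emph{Sharp phase transition for Gaussian percolation in any dimension}, Ann. H. Lebesgue \textbf{5} (2022).
\bibitem{St} K. Stucki, \emph{Continuum percolation for Gibbs point processes}, Electron. Commun. Probab. \textbf{18} (2013).
\bibitem{Ta} H. Tanemura, \emph{Behavior of the supercritical phase of a continuum percolation model on $\R^d$}, J. Appl. Probab. \textbf{30} (1993).
\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. \textbf{141} (2013).
\bibitem{ZP} V. V. Zhikov and A. L. Piatnitski, \emph{Homogenization of random singular structures and random measures}, Izv. Math. \textbf{70} (2006).
\end{thebibliography}

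\end{document}
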